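\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\lep}{|\log\ep|}
\newcommand{\bJ}{\mathbf J}
\newcommand{\bM}{\mathbf M}
\newcommand{\bF}{\mathbf F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cA}{\mathcal A}
\newcommand{\rest}{\llcorner}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spt}{\operatorname{spt}}

\title{Solutions of the Ginzburg-Landau equations concentrating on geodesic nets, or with prescribed non-integer multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
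\maketitle

\noindent{\bf Abstract.}
Solutions of the Ginzburg-Landau equations with logarithmic energy concentrate on stationary varifolds of codimension two, with density in $\{1\}\cup[2,\infty)$. Outside the locally minimizing case, the known converse theorems concern smooth submanifolds with multiplicity one. We prove converse theorems for singular varifolds and for non-integral ones.

In a closed $3$-manifold, consider a nondegenerate stationary geodesic net with no crossings and with vertices of valence at most five. We show that it is a limit of solutions if and only if it can be oriented as a boundary. In every dimension $n\ge3$, we show that the axis of a manifold of revolution with $b_1=0$ is a limit with density $\theta$ if and only if $\theta\in\{1\}\cup[2,\infty)$. This includes the equator $S^{n-2}$ of the round sphere $S^n$.

\section{Introduction}

Let $(M,g)$ be a closed oriented Riemannian manifold of dimension $n\ge3$. We study solutions $u:M\to\C$ of
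\begin{equation}\label{GL}
-\Delta u+\frac1{\ep^2}(|u|^2-1)u=0 .
\end{equation}
They are the critical points of $E_\ep(u):=\mu_\ep(u)(M)$, where
\[
\mu_\ep(u):=\frac{e_\ep(u)}{\pi\lep}\,\mathrm{vol}_g,\qquad
e_\ep(u):=\frac12|du|^2+\frac{(1-|u|^2)^2}{4\ep^2}.
\]
The vorticity of $u=u^1+iu^2$ is the $2$-form $Ju=du^1\wedge du^2$. We identify $Ju/\pi$ with an $(n-2)$-current $\bJ u$.

If $E_\ep(u_\ep)$ stays bounded along a sequence of solutions, the concentrated part of the limiting energy is a stationary rectifiable $(n-2)$-varifold \cite{LR,BBO,Ste}. Pigati and Stern \cite{PS} proved that its density lies in $\{1\}\cup[2,\infty)$. By rescaling the helical solutions of \cite{DDMR}, they also showed that all these values occur along a plane in a Euclidean ball.

Colinet, Jerrard and Sternberg \cite{CJS} asked for the converse:
\begin{center}
\emph{Which minimal varieties of codimension two are limits of solutions of \eqref{GL}?}
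\end{center}
For local minimizers of area, Gamma-convergence gives an answer \cite{JSo,ABO}. Building on \cite{JSt}, it was shown in \cite{CJS} that every bounding nondegenerate closed geodesic in a $3$-manifold is a limit. De Philippis and Pigati \cite{DP} extended this to smooth embedded nondegenerate minimal submanifolds in all dimensions. Badran and del Pino \cite{BdP} treated the magnetic equations by gluing.

These three theorems produce smooth limits of multiplicity one. The varifolds allowed by the compactness theory can be singular, and their multiplicity can be a non-integer. We show that both features can be prescribed on a fixed closed manifold.

In dimension three, the singular integral limits are geodesic nets. A \emph{crossing} is a vertex of valence four at which two geodesics pass straight through each other. The other terms are defined in Section \ref{ss:nets}.

\begin{theorem}\label{thm:net}
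Let $n=3$, and let $\Gamma\subset M$ be a nondegenerate stationary geodesic net with no crossings, whose vertices have valence at most five. The following are equivalent.
\begin{enumerate}
\item[(a)] For some sequence $\ep\to0$ there are solutions of \eqref{GL} with $\mu_\ep(u_\ep)\rightharpoonup\cH^1\rest\Gamma$.
\item[(b)] The edges of $\Gamma$ can be oriented so as to form a cycle $T$ that vanishes in $H_1(M;\mathbb Z)$.
\end{enumerate}
For each $T$ as in (b), such solutions exist for all small $\ep$, and they can be chosen with $\bJ u_\ep\to T$.
\end{theorem}

The new assertion is (b)$\Rightarrow$(a). The reverse implication follows from \cite{PS}. If $H_1(M;\mathbb Z)=0$, condition (b) says just that every vertex has valence four. Nondegeneracy holds for all nets when the metric is generic \cite{Sta} or negatively curved. A net as in (b) is never a local minimizer among cycles, since each vertex can be shortened by reconnecting the strands. The closest earlier example that we know is an entire solution in $\R^3$ vanishing on two orthogonal lines, obtained by Caselli and Picenni using reflections \cite{CP}.

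For the second result, let $d\ge2$ be an integer. We call a connected submanifold $\Sigma$ an \emph{axis of order $2d$} if there are an isometry $R$ with $R^{2d}=\mathrm{id}$ fixing $\Sigma$ pointwise, and a smooth map $w:M\to\C$, such that
\[
0\text{ is a regular value of }w,\qquad w^{-1}(0)=\Sigma,\qquad w\circ R=e^{i\pi/d}w .
\]
An axis is totally geodesic, and it is oriented by $w$. No stability or nondegeneracy is assumed.

\begin{theorem}\label{thm:axis}
Let $n\ge3$ and $b_1(M)=0$, and let $\Sigma$ be an axis of order $2d$. For every $\theta\in[d,d+1]$ and all small $\ep$ there is a solution $u_\ep$ of \eqref{GL} such that
\[
\mu_\ep(u_\ep)\rightharpoonup\theta\,\cH^{n-2}\rest\Sigma,\qquad \bJ u_\ep\to d\,[\Sigma]\qquad\text{as }\ep\to0 .
\]
\end{theorem}

\begin{corollary}\label{cor}
Let $b_1(M)=0$. Suppose that an isometric circle action $(R_\varphi)$ fixes $\Sigma=w^{-1}(0)$ pointwise, where $\Sigma$ is connected, $0$ is a regular value of $w$, and $w\circ R_\varphi=e^{i\varphi}w$. Then, for $\theta>0$, the measure $\theta\,\cH^{n-2}\rest\Sigma$ is a limit of energy measures of solutions if and only if $\theta\in\{1\}\cup[2,\infty)$. In particular this holds for $S^{n-2}$ in the round sphere $S^n$.
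\end{corollary}

The two theorems have a common proof, which uses neither the heat flow nor gluing. It has three parts.

\begin{itemize}
\item In Section \ref{sec:rigid} we show that no other limit of solutions with the same energy lies near the target. This replaces the non-existence results for varifolds in \cite{CJS,DP}. It depends on the density gap of \cite{PS}.

\item In Section \ref{sec:classes} we find local min-max classes whose level tends to the mass of the target. For a net, each vertex is a mountain pass between its two reconnections. No linear functional of the vorticity detects the reconnection, so we use separating functions. The unstable directions of the edges are handled by White's penalization \cite{Wh}, as in \cite{DP}. For an axis we use sets of genus about $\ep^{-(n-2)\alpha}$, in the spirit of Clark \cite{Cl}. The Borsuk--Ulam theorem then forces the $d$ vortex sheets to within distance about $\ep^\alpha$ of $\Sigma$, and this determines $\theta$.

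\item In Section \ref{sec:proof} we localize the critical points. We penalize energy away from the target by a conformal change of metric, so that critical points of the penalized functional are exact solutions for a nearby metric. Struwe's monotonicity trick \cite{Str} shows that an arbitrarily small change suffices, and Section \ref{sec:rigid} then shows that the change is zero. Derivatives of min-max values with respect to the metric were used to locate minimal hypersurfaces in \cite{MNS}.
\end{itemize}

We do not settle the converse problem in general. Two cases remain open.
\begin{itemize}
\item At a vertex of valence six or more, there are many reconnections, and we do not know whether they always give a min-max class. Our rigidity argument also fails there.
\item Theorem \ref{thm:axis} uses the isometry $R$ in an essential way. We do not know whether non-integer densities occur for a generic metric.
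\end{itemize}

\section{Background and notation}

We write $k=n-2$. For a current $T$, we denote by $\bM(T)$ its mass, by $\|T\|$ its mass measure, and by
$\bF(T)=\sup\{T(\phi):|\phi|\le1,\ |d\phi|\le1\}$ its flat norm. Convergence of currents is in $\bF$. We write $D_t\subset\C$ for the open disc of radius $t$ about $0$, and $\Pi$ for the nearest point retraction of $\C$ onto $\overline{D_1}$. The map $u\mapsto\Pi u$ is continuous on $H^1$. Integration by parts gives
\begin{equation}\label{Jcont}
\bF(\bJ u-\bJ v)\le C\|u-v\|_{L^2}\big(\|du\|_{L^2}+\|dv\|_{L^2}\big).
\end{equation}

\subsection{Geodesic nets}\label{ss:nets}

Let $G$ be a finite graph whose vertices have valence at least three. A \emph{stationary geodesic net} $\Gamma$ is the image of an injective map $\gamma^0:G\to M$ with two properties. Each edge is a geodesic of constant speed, parametrized on $[0,1]$. At each vertex, the unit tangents $\nu_i$ pointing into the edges sum to zero.

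Let $\xi$ be a continuous $H^1$ vector field along $\gamma^0$. On each edge write $\xi=\xi^\perp+f\tau$, with $\tau$ the unit tangent. The second variation of length is
\[
Q(\xi,\xi)=\sum_e\int_e|\nabla_\tau\xi^\perp|^2-\langle \mathrm{Rm}(\xi^\perp,\tau)\tau,\xi^\perp\rangle\,ds .
\]
The net is \emph{nondegenerate} if $\xi^\perp=0$ for every $\xi$ in the kernel of $Q$.

On the Hilbert manifold of continuous $H^1$ maps $\gamma:G\to M$, put
\[
\cL(\gamma):=\sum_e\|\gamma_e'\|_{L^2(0,1)} .
\]
This is at least the length of $\gamma$, with equality when each edge has constant speed. It is smooth near its critical point $\gamma^0$. If the edges are oriented, we also regard $\gamma$ as a $1$-current.

\begin{lemma}\label{lem:index}
Let $\Gamma$ be nondegenerate, of length $L$, and oriented as a cycle. Then $\gamma^0$ is an isolated critical point of $\cL$. Moreover, there are $\ell\ge0$, $K>0$, smooth $1$-forms $\omega_1,\dots,\omega_\ell$ vanishing on $\Gamma$ and near the vertices, and continuous edgewise smooth fields $\xi_1,\dots,\xi_\ell$, with the following properties. Put $P(T'):=(T'(\omega_j))_{j\le\ell}$. Then
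\begin{equation}\label{white}
\cL(\gamma)+K|P(\gamma)|^2\ge L\qquad\text{for all $\gamma$ near $\gamma^0$ in $H^1$.}
\end{equation}
For small $b\in\R^\ell$, the net $\gamma^b=\exp_{\gamma^0}(\sum b_j\xi_j)$ satisfies
\begin{equation}\label{down}
\cL(\gamma^b)\le L-c|b|^2,\qquad P(\gamma^b)\cdot b\ge\tfrac12|b|^2 .
\end{equation}
\end{lemma}

\begin{proof}
The Hessian of $\cL$ is $I=Q+\sum_e\int_e(f'-\overline{f'})^2ds$, where the bar denotes the mean over $e$. It is a compact perturbation of a coercive form. If $\xi^\perp=0$, then $\xi$ vanishes at the vertices, and so $I(\xi,\xi)>0$ unless $\xi=0$. If $\xi\in\ker I$, testing with tangential fields shows that $f$ is affine on each edge. Hence $\xi\in\ker Q$, so $\xi^\perp=0$ and $\xi=0$. Thus $I$ is invertible, and $\gamma^0$ is isolated.

Let $N(\xi,\xi)=\sum_e\int_e|\xi^\perp|^2$. By the above, $I+CN$ is coercive for large $C$. Let $\xi_1,\dots,\xi_\ell$ be $N$-orthonormal eigenfields of $I$ relative to $N$ that span the negative eigenspace. Then $I$ is coercive on their $N$-orthogonal complement.

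Approximate $\xi_j^\perp$ in $L^2$ by smooth normal fields $\eta_j$ vanishing near the vertices. If the approximation is good enough, then $I+K\sum_jN(\cdot,\eta_j)^2$ is coercive for some $K$, and the matrix $N(\xi_i,\eta_j)$ is close to the identity. In Fermi coordinates $(y,s)$ about the edges, let $\omega_j=\langle y,\eta_j(s)\rangle\,ds$, cut off away from the edge. The differential of $\gamma\mapsto\gamma(\omega_j)$ at $\gamma^0$ is $N(\cdot,\eta_j)$. Taylor's formula now gives \eqref{white} and \eqref{down}.
\end{proof}

\subsection{Coordinates near an axis}

On each normal plane of $\Sigma$, the differential $dw$ intertwines two rotations by $\pi/d$. It is therefore conformal, and after normalization it trivializes the normal bundle isometrically. The exponential map gives coordinates $(y,z)\in D_{3t_0}\times\Sigma$ in which
\[
R(y,z)=(e^{i\pi/d}y,z),\qquad g=(1+O(|y|))(|dy|^2+g_\Sigma).
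\]
We write $\mathrm p(y,z)=z$. After multiplying $w$ by a positive invariant function, interpolating, and decreasing $t_0$, we may assume that $w=y$ in this tube.

\subsection{Gamma-convergence estimates}

\begin{theorem}[\cite{JSo,ABO}; see {\cite[Section 1.2]{DP}} for manifolds]\label{thm:gamma}
Suppose $|u_\ep|\le1$ and $E_\ep(u_\ep)\le C$. Along a subsequence, $\mu_\ep(u_\ep)\rightharpoonup\mu$ and $\bJ u_\ep\to T'$, where $T'$ is an integral cycle and $\|T'\|\le\mu$. The same holds locally in a planar domain, where $T'$ is a finite sum of point masses with integer weights.
\end{theorem}

\begin{theorem}[{\cite[Theorems 4.1 and 6.1]{SS}}]\label{thm:balls}
Let $D'\Subset D$ be discs and let $\lambda\in(0,1)$. Let $v_\ep:D\to\overline{D_1}$ be smooth, with $\int_De_\ep(v_\ep)\le\Lambda\pi\lep$. For small $\ep$, the set $\{|v_\ep|\le\frac12\}\cap D'$ is covered by finitely many disjoint closed discs of total radius at most $\ep^\lambda$. Their centres $a_i$ and degrees $d_i$ satisfy
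\[
\sum|d_i|\le\frac{\Lambda}{1-\lambda}+o(1),\qquad
\Big|\int\phi\,Jv_\ep-\pi\sum d_i\phi(a_i)\Big|\le C\ep^\lambda\lep\operatorname{Lip}\phi
\]
for every Lipschitz function $\phi$ supported in $D'$.
\end{theorem}

\subsection{Asymptotic analysis of solutions}

We call $(\mu,T')$ a \emph{limit pair} if it arises as in Theorem \ref{thm:gamma} from solutions of \eqref{GL} for metrics $g_\ep$ that converge smoothly to $g$.

\begin{theorem}[\cite{PS}]\label{thm:PS}
Let $(\mu,T')$ be a limit pair.
\begin{enumerate}
\item[(i)] $\mu=\|V\|+|h|^2\mathrm{vol}_g$, where $V$ is a stationary rectifiable $k$-varifold and $h$ is a harmonic $1$-form. The sets $\{|u_\ep|\le\frac12\}$ converge to $\spt V$ in the Hausdorff sense.
\item[(ii)] The density of $V$ belongs to $\{1\}\cup[2,\infty)$ almost everywhere.
\item[(iii)] At almost every point where this density is $1$, the current $T'$ has multiplicity $\pm1$.
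\end{enumerate}
\end{theorem}

Part (i) is Theorem 1.1 and Section 2.1 of \cite{PS}, and part (ii) is Corollary 1.5 there. Part (iii) is not in the statement of their Theorem 1.4, but it is the content of its proof, which shows that density less than $2$ forces a single vortex of degree $\pm1$; see \cite[Section 1.3]{PS}. Note that $\|T'\|\le\|V\|$, since $\|T'\|$ is singular with respect to volume.

\subsection{The two settings}

From now on we work in one of two settings. Each specifies a set $S$, a cycle $T$, a measure $\mu_*$, a closed subspace $X\subset H^1(M;\C)$, and an involution $\iota$ of $X$.
\begin{itemize}
\item[(N)] $S=\Gamma$ and $T$ are as in Theorem \ref{thm:net}(b), $\mu_*=\cH^1\rest\Gamma$, $X=H^1(M;\C)$, and $\iota=\mathrm{id}$. Every vertex has two incoming and two outgoing half-edges, and no two of the four tangents are parallel.
\item[(A)] $S=\Sigma$ is as in Theorem \ref{thm:axis}, $T=d[\Sigma]$, and $\mu_*=\theta\,\cH^k\rest\Sigma$ with $d<\theta<d+1$. Here $X=\{u:u\circ R^2=u\}$ and $\iota u=-u\circ R$.
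\end{itemize}
Let $L=\mu_*(M)$. Fix a smooth function $\psi:M\to[0,1]$ whose zero set is $S$, and which is $R$-invariant in setting (A). Put
\[
\mathcal D_\ep(u):=\int\psi\,d\mu_\ep(u),\qquad
\cU:=\{u\in X:\ |u|\le1,\ \bF(\bJ u-T)<\rho\},
\]
where $\rho>0$ will be small. The involution $\iota$ preserves $E_\ep$, $\mathcal D_\ep$ and $\cU$.

\section{Non-existence results for nearby limits}\label{sec:rigid}

We use the monotonicity formula, the constancy theorem, and Allard's regularity and compactness theorems for stationary varifolds of density at least one \cite{Al,Si}.

\begin{proposition}\label{prop:rigidN}
In setting (N) there is $\rho>0$ such that every limit pair with $\mu(M)\le L$ and $\bF(T'-T)\le\rho$ has $\mu=\mu_*$.
\end{proposition}

\begin{proof}
Let $(\mu_j,T_j)$ be limit pairs with $\mu_j(M)\le L$ and $T_j\to T$, and let $V_j$ be the associated varifolds. It suffices to show that $\mu_j=\mu_*$ for large $j$.

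Since $\|T_j\|\le\|V_j\|$ and $\bM(T)=L$, lower semicontinuity gives $\|V_j\|\rightharpoonup\cH^1\rest\Gamma$. By monotonicity the supports converge as well. By Allard's theorem, away from the vertices $V_j$ consists of geodesic segments converging smoothly to the edges. Their multiplicities are constant and close to $1$, hence equal to $1$ by Theorem \ref{thm:PS}(ii). Fix a vertex $v$, with tangents $\nu_1,\dots,\nu_4$, and a small ball $B$ about $v$.

\emph{Step 1: for large $j$, some $x_j\in B$ has density at least $2$.}
Suppose not. Then in $B$ the varifold $V_j$ has multiplicity one, and $\|V_j\|=\|T_j\|$ by Theorem \ref{thm:PS}(iii). By \cite{AA}, $V_j$ is locally a finite union of geodesic segments. As the density is below $2$, its singular points are triple junctions. A cycle cannot have multiplicity $\pm1$ on exactly three segments that meet at a point. So $V_j$ is a union of disjoint geodesics in $B$. In the limit, two of the $\nu_i$ are opposite, contrary to our hypothesis.

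\emph{Step 2: in $B$, $V_j$ consists of four geodesics issuing from $x_j$.}
Clearly $x_j\to v$. Consider the radii $t$ such that, in $B\setminus\overline{B_t(x_j)}$, $V_j$ consists of four disjoint geodesic segments of multiplicity one that join $\partial B$ to $\partial B_t(x_j)$. Let $t_j$ be their infimum. Then $t_j\to0$.

Suppose that $t_j>0$ along a subsequence, and dilate about $x_j$ by $1/t_j$. A further subsequence converges to a stationary varifold $V_\infty$ in $\R^3$ with density at least $2$ at the origin. The density of $\Gamma$ at $v$ is $2$, so monotonicity gives $\|V_\infty\|(B_t)\le4t$ for all $t$. Hence $V_\infty$ is a cone of density $2$, and it is a finite union of rays.

The four segments converge to half-lines with directions $\nu_i$. So $V_\infty$ contains each ray $\R_+\nu_i$ with multiplicity at least one, and therefore equals their sum. By Allard's theorem, $V_j$ consists of four disjoint geodesic segments in the annulus $t_j/2<\dist(\cdot,x_j)<2t_j$. This contradicts the definition of $t_j$. Thus $t_j=0$ for large $j$.

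\emph{Step 3.} We now know that $V_j$ is a stationary net modelled on $G$, whose edges converge smoothly to those of $\Gamma$. With constant speed parametrizations it is a critical point of $\cL$. By Lemma \ref{lem:index} it equals $\Gamma$ for large $j$. Since $\mu_j(M)\le L$, there is no diffuse part, and $\mu_j=\mu_*$.
\end{proof}

\begin{proposition}\label{prop:rigidA}
In setting (A) there is $r>0$ with the following property. If a limit pair arises from solutions in $X$, and if $\mu(M)=L$ and $\int\psi\,d\mu\le10r$, then $\mu=\mu_*$.
\end{proposition}

\begin{proof}
Let $\mu_j$ be such limits, with $\int\psi\,d\mu_j\to0$. Since $b_1(M)=0$, we have $\mu_j=\|V_j\|$. By monotonicity, $\spt V_j\to\Sigma$. By the constancy theorem, $V_j\to\theta\Sigma$ as varifolds. Let $m_j=\|V_j\|(M\setminus\Sigma)$. We show that $m_j=0$ for large $j$, and the constancy theorem then completes the proof.

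\emph{Step 1: $m_j\to0$.}
Let $\lambda_j=\mathrm p_\#\|V_j\|$. Test stationarity with fields $\phi(z)\partial_{z^a}$ in a chart of $\Sigma$. This gives
\[
D\lambda_j=\operatorname{div}Y_j+Z_j ,
\]
where $Y_j$ and $Z_j$ are measures. The total variation of $Y_j$ tends to $0$, because the tangent planes converge in the mean, and that of $Z_j$ is bounded.

Allard's strong constancy lemma states that nonnegative measures of bounded mass satisfying such an equation are locally precompact in total variation; see \cite{Al2} and \cite[Section 4]{DDG}. Hence $\lambda_j\to\theta\,\cH^k\rest\Sigma$ in total variation.

Let $n_j(z)$ be the sum of the multiplicities of $V_j$ over the fibre $\mathrm p^{-1}(z)$. The tangential Jacobian of $\mathrm p$ tends to $1$ in the mean with respect to $\|V_j\|$. The area formula therefore gives $n_j\to\theta$ in $L^1(\Sigma)$.

Let $G_j$ be the set of $z$ whose fibre carries multiplicity at some point off $\Sigma$. Such points come in orbits of size $d$ under $R^2$. By Theorem \ref{thm:PS}(ii), almost everywhere on $G_j$ we have
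\[
n_j\in\{d\}\cup[d+1,\infty).
\]
Since $d<\theta<d+1$, it follows that $\cH^k(G_j)\to0$. Hence $m_j\le\int_{G_j}n_j+o(1)\to0$.

\emph{Step 2: $m_j=0$ for large $j$.}
Let $t=\dist(\cdot,\Sigma)$. As $\Sigma$ is totally geodesic, $\operatorname{Hess}(t^2/2)\ge dt\otimes dt-Ct^2g$ near $\Sigma$. Stationarity gives
\[
\int|\nabla^{V_j}t|^2\,d\|V_j\|\le C\int t^2\,d\|V_j\| .
\]
Apply H\"older's inequality, and then the Sobolev inequality for stationary varifolds of density at least one \cite[Section 7]{Al}, to the function $t^2$. With all norms taken with respect to $\|V_j\|$, and with $k/(k-1)=\infty$ if $k=1$,
\[
\int t^2\le m_j^{1/k}\|t^2\|_{L^{k/(k-1)}}\le Cm_j^{1/k}\int\big(t|\nabla^{V_j}t|+t^2\big)\le Cm_j^{1/k}\int t^2 .
\]
So $t=0$ on $\spt V_j$ for large $j$.
\end{proof}

\section{Finding good min-max classes}\label{sec:classes}

This section proves the following statement in both settings.

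\begin{proposition}\label{prop:class}
Let $\rho$ be small enough, and let $r>0$. There is $\delta>0$ such that, for all small $\ep$, there exist a class $\cA_\ep$ of compact $\iota$-invariant subsets of $\cU$ and a possibly empty set
$\mathcal B_\ep\subset\{E_\ep\le L-\delta,\ \mathcal D_\ep\le r\}$ with these properties.
\begin{enumerate}
\item[(1)] Suppose that $A\in\cA_\ep$, and that $\Phi:A\to\cU$ is continuous, commutes with $\iota$, and is the identity on $A\cap\mathcal B_\ep$. Then $\Phi(A)\in\cA_\ep$.
\item[(2)] Some $A\in\cA_\ep$ has $\max_AE_\ep\le L+o(1)$ and $\max_A\mathcal D_\ep\le r$.
\item[(3)] $\liminf_{\ep\to0}\ \inf_{A\in\cA_\ep}\max_AE_\ep\ge L$.
\end{enumerate}
\end{proposition}

\subsection{Saddle point property of a net}

Let $m$ be the number of vertices. Fix $t_1$ so small that the balls $B_v=B_{3t_1}(v)$ are convex, disjoint, disjoint from the supports of the $\omega_j$, and meet $\Gamma$ in four radial segments.

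At a vertex $v$, label the incoming half-edges $1,2$ and the outgoing ones $3,4$. The \emph{pairing $+$} is $\{1,3\},\{2,4\}$, and the \emph{pairing $-$} is $\{1,4\},\{2,3\}$. In each case the pair containing $1$ is called the first pair. Put
\[
n_v^+=\nu_1+\nu_3,\qquad n_v^-=\nu_1+\nu_4 .
\]
These vectors are nonzero. The product $\langle\nu_i,n_v^\pm\rangle$ equals $\frac12|n_v^\pm|^2$ on the first pair of the pairing $\pm$, and $-\frac12|n_v^\pm|^2$ on the second. Let $K_{v,i}\subset B_v$ be a thin closed neighbourhood of the part of half-edge $i$ at distance between $t_1$ and $2t_1$ from $v$.

Let $\cK$ be the compact set of integral cycles $T'$ with $\bM(T')\le L$ and $\bF(T'-T)\le\rho$. For $\eta\in(0,1)$, let $\cK_v^\pm(\eta)$ be the set of $T'\in\cK$ for which there is an $\eta^{-1}$-Lipschitz function $f:M\to[0,1]$ such that
\begin{itemize}
\item $f=0$ on the sets $K_{v,i}$ of the first pair of the pairing $\pm$, and $f=1$ on those of the second;
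\item $\int_{B_v}|\partial_\tau f|\,d\|T'\|\le2-\eta$, where $\tau$ is the tangent to $T'$.
\end{itemize}
The integral is the mass of $\partial(T'\rest f)$ in the open set $B_v$. It is lower semicontinuous under convergence of $T'$ and uniform convergence of $f$. By the Arzel\`a--Ascoli theorem, the sets $\cK_v^\pm(\eta)$ are compact.

\begin{lemma}\label{lem:saddle}
If $\rho$ is small enough, the following hold for all $\eta\in(0,1)$.
\begin{enumerate}
\item[(i)] $\cK_v^+(\eta)\cap\cK_v^-(\eta)=\emptyset$ for every $v$.
\item[(ii)] If $T'\in\cK$ lies in none of the sets $\cK_v^\pm(\eta)$, and $P(T')=0$, then $\bM(T')\ge L-2m\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T_j\to T$ be integral cycles with $\bM(T_j)\le L$. It suffices to show that, for $j$ large independently of $\eta$, the cycle $T_j$ violates neither statement. Note that $\|T_j\|\rightharpoonup\|T\|$.

\emph{Step 1: decomposition.}
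Slice by the distance to a vertex $v$. The integral over $t\in(t_1,2t_1)$ of the masses of the slices of $T_j$ is at most $4t_1+o(1)$. The slices also converge in measure to those of $T$. So for some radius in $(t_1,2t_1)$, the slice of $T_j$ consists of exactly four points, one close to each half-edge and with the same sign as for $T$.

Cut $T_j$ along these spheres and apply \cite[4.2.25]{Fe} to each piece. We obtain two \emph{inner arcs} in each ball, $2m$ \emph{outer arcs}, and a sum $Z_j$ of closed curves. The measure $\|T_j\|$ is the sum of their mass measures.

The mass of $T_j$ outside any neighbourhood of $\Gamma$ tends to zero. So the arcs lie in shrinking neighbourhoods of $\Gamma$. It follows that each outer arc runs along one edge, and that each inner arc passes near the vertex, from an incoming to an outgoing half-edge. The length of each arc is thus at least that of the corresponding piece of $\Gamma$, up to $o(1)$. Since the total is at most $L$, equality holds up to $o(1)$ for each arc. Consequently each arc is uniformly close to its piece of $\Gamma$, and $\bM(Z_j)\to0$.

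\emph{Step 2: proof of (i).}
Suppose the inner arcs at $v$ realize the pairing $-$. If $f$ has the values prescribed for the pairing $+$, then each inner arc joins $\{f=0\}$ to $\{f=1\}$. Hence $\int_{B_v}|\partial_\tau f|\,d\|T_j\|\ge2$, and $T_j\notin\cK_v^+(\eta)$. The other case is symmetric.

\emph{Step 3: proof of (ii).}
Let $d_v$ be the distance between the two inner arcs at $v$. Then $d_v\to0$, and the points that realize it tend to $v$. We claim that
\begin{equation}\label{gap}
2d_v\le\|Z_j\|(B_v)+2\eta .
\end{equation}
We may assume $d_v\ge\eta$. For each inner arc, form its union with the two sets $K_{v,i}$ containing its ends and with the adjacent parts of the outer arcs in $B_v$. Call these unions $S_1$ and $S_2$, where $S_1$ belongs to the first pair. For large $j$ we have $\dist(S_1,S_2)=d_v$.

The function $f=\min\{1,\dist(\cdot,S_1)/d_v\}$ is $\eta^{-1}$-Lipschitz, vanishes on $S_1$, and equals $1$ on $S_2$. Only $Z_j$ contributes to its variation along $T_j$ in $B_v$. Since $T_j\notin\cK_v^\pm(\eta)$, we get $\|Z_j\|(B_v)/d_v>2-\eta$. This implies \eqref{gap}.

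At each vertex, join the two inner arcs by a shortest segment, traversed once in each direction. This produces a map $\gamma_j:G\to M$ whose current is $T_j-Z_j$. Parametrize its edges with constant speed. They converge uniformly to those of $\gamma^0$, and their lengths converge, so $\gamma_j\to\gamma^0$ in $H^1$.

Put $z_j=\|Z_j\|(M\setminus\bigcup B_v)$. By \eqref{gap},
\[
\cL(\gamma_j)=\bM(T_j)-\bM(Z_j)+\sum_v2d_v\le\bM(T_j)-z_j+2m\eta .
\]
Also $|P(\gamma_j)|=|P(Z_j)|\le Cz_j$. As $z_j\to0$, we have $K|P(\gamma_j)|^2\le z_j$ for large $j$. Now \eqref{white} gives $L\le\bM(T_j)+2m\eta$.
\end{proof}

\subsection{A family of reconnections}

For each vertex and each sign, fix a field $\zeta_v^\pm$ along the edges, smooth on each closed edge and supported in $B_{t_1}(v)$. At $v$ it is required to equal $n_v^\pm$ on the first pair of the pairing $\pm$, and $-n_v^\pm$ on the second. For small $s>0$, let
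\[
p=(a,b)\in\mathcal Q:=[-s,s]^m\times\{b\in\R^\ell:|b|\le s\}.
\]
Displace each edge by the exponential of
\[
\sum_jb_j\xi_j+\sum_v|a_v|\,\zeta_v^{\operatorname{sgn}a_v}.
\]
The endpoints agree in pairs, so the displaced edges form a cycle $T_p$.

At $p=0$, the derivative of the length with respect to $|a_v|$ is $-2|n_v^\pm|^2$. Together with \eqref{down}, this gives for small $s$
\begin{equation}\label{Tp}
\bM(T_p)\le L-c\sum_v|a_v|-c|b|^2,\qquad P(T_p)=P(\gamma^b).
\end{equation}

Suppose $a_v=\pm s$, and use normal coordinates $x$ at $v$. The two strands of $T_p$ have their corners at $x_b+sn_v^\pm$ and $x_b-sn_v^\pm$, where $x_b=\sum b_j\xi_j(v)$. Moving away from the corners, $\langle x,n_v^\pm\rangle$ increases along the first strand and decreases along the second. A truncated affine function of $\langle x,n_v^\pm\rangle$ therefore shows that
\begin{equation}\label{faces}
T_p\in\cK_v^\pm(\eta)\qquad\text{if }a_v=\pm s\text{ and }\eta\le cs .
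\end{equation}

\begin{lemma}\label{lem:dataN}
For small $s$ there are continuous maps $p\mapsto u_{\ep,p}$ from $\mathcal Q$ to $H^1(M;\C)$, with $|u_{\ep,p}|\le1$, such that, uniformly in $p$,
\[
\bJ u_{\ep,p}\to T_p,\qquad E_\ep(u_{\ep,p})\le\bM(T_p)+o(1),\qquad
\mathcal D_\ep(u_{\ep,p})\le L\max_{\spt T_p}\psi+o(1).
\]
\end{lemma}

The proof is in Appendix \ref{app:net}.

\begin{proof}[Proof of Proposition \ref{prop:class} in setting (N)]
Take $\rho$ as in Lemma \ref{lem:saddle}. Choose $s$ so small that, for small $\ep$, all the maps $u_{\ep,p}$ lie in $\cU$ and have $\mathcal D_\ep\le r$. Let $\mathcal B_\ep=\{u_{\ep,p}:p\in\partial\mathcal Q\}$. Let $\cA_\ep$ consist of the images of the continuous maps $H:\mathcal Q\to\cU$ with $H(p)=u_{\ep,p}$ on $\partial\mathcal Q$. Property (1) is clear. Property (2) and the bound on $\mathcal B_\ep$ follow from \eqref{Tp} and Lemma \ref{lem:dataN}.

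To prove (3), fix $\eta\le cs$. With distances measured in the flat norm, define a Lipschitz map into $\R^{m+\ell}$ by
\[
\Psi(T')=\Big(\big(\dist(T',\cK_v^-(\eta))-\dist(T',\cK_v^+(\eta))\big)_v\,,\ P(T')\Big).
\]
By \eqref{faces} and Lemma \ref{lem:saddle}(i), the $v$-component of $\Psi(T_p)$ has the sign of $a_v$ when $|a_v|=s$, and it is bounded away from zero there. When $|b|=s$ we have $P(T_p)\cdot b\ge s^2/2$.

For small $\ep$, the map $p\mapsto\Psi(\bJ H(p))$ is therefore homotopic on $\partial\mathcal Q$ to the identity, through maps that do not vanish. So it has a zero, and every $A\in\cA_\ep$ contains some $u_\ep$ with $\Psi(\bJ u_\ep)=0$.

Suppose that $E_\ep(u_\ep)\to L'<L$ along a sequence. Theorem \ref{thm:gamma} yields $T'\in\cK$ with $\bM(T')\le L'$ and $\Psi(T')=0$. By Lemma \ref{lem:saddle}(i), $T'$ lies in none of the sets $\cK_v^\pm(\eta)$. By Lemma \ref{lem:saddle}(ii), $L'\ge L-2m\eta$. Since $\eta$ can be taken arbitrarily small, (3) follows.
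\end{proof}

\subsection{Sets of large genus near an axis}

In setting (A), define $\alpha\in(0,\frac12)$ and $N$ by
\[
\theta=d+(d^2-d)\alpha,\qquad N=\lceil\ep^{-k\alpha}\rceil .
\]
A map $f$ on an $\iota$-invariant set is \emph{odd} if $f(\iota u)=-f(u)$. Let $\mathcal B_\ep=\emptyset$. Let $\cA_\ep$ be the class of compact $\iota$-invariant sets $A\subset\cU$ such that every continuous odd map $A\to\R^N$ has a zero. Property (1) is immediate. Property (2) follows from the next lemma and the Borsuk--Ulam theorem.

\begin{lemma}\label{lem:dataA}
There are continuous maps $U_\ep:S^N\to X$ with $U_\ep(-x)=\iota U_\ep(x)$ and $|U_\ep(x)|\le1$, such that, uniformly in $x$,
\[
\bJ U_\ep(x)\to T,\qquad E_\ep(U_\ep(x))\le L+o(1),\qquad \mathcal D_\ep(U_\ep(x))\to0 .
\]
\end{lemma}

The proof is in Appendix \ref{app:axis}. It remains to prove (3), and we begin with an estimate on a single normal disc.

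Fix $\beta\in(0,\alpha)$, and put $\theta_\beta=d+(d^2-d)\beta$. Let $\chi$ be a radial cutoff equal to $1$ on $D_{2t_0}$ and compactly supported in $D_{3t_0}$. Let $\chi_*$ be a smooth function equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Set
\[
\zeta_\ep(y)=\Big(\frac y{|y|}\Big)^d\chi(y)\,\chi_*\Big(\frac{|y|}{\ep^\beta}\Big).
\]

\begin{lemma}\label{lem:disc}
Let $v_\ep:D_{3t_0}\to\overline{D_1}$ be smooth and invariant under rotation by $2\pi/d$. Assume that, along a sequence $\ep\to0$:
\begin{enumerate}
\item[(i)] $\int e_\ep(v_\ep)\le\Lambda\pi\lep$ for some $\Lambda<d+1$;
\item[(ii)] $Jv_\ep/\pi\to\nu$ in distributions, and $\nu(D_t)=d$ for some $t<2t_0$;
\item[(iii)] $\int\zeta_\ep Jv_\ep\to0$.
\end{enumerate}
Then for every $t'\in(0,t_0)$,
\[
\liminf\frac1{\pi\lep}\int_{D_{t'}}e_\ep(v_\ep)\ge\theta_\beta .
\]
\end{lemma}

\begin{proof}
By Theorem \ref{thm:gamma}, $\nu$ has integer weights and mass less than $d+1$. By (ii), it is therefore supported in $D_t$.

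Apply Theorem \ref{thm:balls} with some $\lambda\in(\beta,\frac12)$. For small $\ep$ it gives
\[
\sum|d_i|<2(d+1)\le3d .
\]
Take the union of the discs and all their rotations by multiples of $2\pi/d$. Its connected components $O$ have diameter at most $2d\ep^\lambda$. Let $d_O$ be the degree of $v_\ep$ around $O$, which is the sum of the $d_i$ of the original discs in $O$, and pick $a_O\in O$. The rotations permute the components and preserve their degrees. Moreover $\sum|d_O|<3d$, and
\begin{equation}\label{moment}
\frac1\pi\int\phi\,Jv_\ep=\sum_Od_O\phi(a_O)+o(1)\qquad\text{if }\operatorname{Lip}\phi\le C\ep^{-\beta}.
\end{equation}

Fewer than $3d$ components have nonzero degree. So, along a subsequence, they all avoid a fixed annulus in $D_{3t_0}\setminus D_{2t_0}$. Since $\nu$ vanishes outside $D_t$, we may replace $\chi$ in (iii) by a cutoff whose gradient is supported in this annulus. From now on we consider only the components it encloses. By \eqref{moment} and (ii), their degrees sum to $d$.

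A component that is fixed by a nontrivial rotation lies within $C\ep^\lambda$ of the origin. Let $d_0$ be the total degree of such components. The others form orbits of size $d$. Summing over one representative of each of these orbits,
\[
\frac{d_0}d+\sum d_O=1,\qquad \frac{|d_0|}d+\sum|d_O|<3 .
\]
The first relation shows that $d_0/d$ is an integer, and hence that the second sum is odd. So the second sum equals $1$.

Suppose some component of nonzero degree is not contained in $D_{3\ep^\beta}$. Then its orbit is the only orbit of size $d$ with nonzero degree, and $d_O=1$. By \eqref{moment}, $|\int\zeta_\ep Jv_\ep|\to\pi d$, contrary to (iii). So all components of nonzero degree lie in $D_{3\ep^\beta}$.

Let $\phi$ be $1$ on $D_{5\ep^\beta}$, $0$ outside $D_{t'}$, and harmonic in the annulus $A$ between them. Use \eqref{moment}, integrate by parts, and recall that $|v_\ep|\le1$. This gives
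\[
\pi d+o(1)=\int\phi\,Jv_\ep\le\tfrac12\|dv_\ep\|_{L^2(A)}\|d\phi\|_{L^2},\qquad
\|d\phi\|_{L^2}^2=\frac{2\pi}{\beta\lep+O(1)} .
\]
Hence $\int_Ae_\ep(v_\ep)\ge(d^2\beta-o(1))\pi\lep$.

Finally, dilate $D_{5\ep^\beta}$ to $D_5$, which changes the parameter $\ep$ to $\ep^{1-\beta}$. By \eqref{moment}, any limit of the rescaled Jacobians has mass at least $d$. By Theorem \ref{thm:gamma}, this disc carries energy at least $(d(1-\beta)-o(1))\pi\lep$. Adding the two bounds proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:class}(3) in setting (A)]
\emph{Step 1: an odd map.}
For $u\in X$, let
\[
q_u(z)=\int_{D_{3t_0}\times\{z\}}\zeta_\ep\,Ju .
\]
Since $\zeta_\ep\circ R=-\zeta_\ep$, we have $q_{\iota u}=-q_u$. Since $Ju$ is closed, $dq_u$ is the fibre integral of $d\zeta_\ep\wedge Ju$. Hence
\[
\|dq_u\|_{L^1(\Sigma)}\le C\ep^{-\beta}\lep\,E_\ep(u).
\]

Fix $\alpha'\in(\beta,\alpha)$. Cover $\Sigma$, with bounded overlap, by $O(\ep^{-k\alpha'})$ balls of radius $\ep^{\alpha'}$. For small $\ep$, the integrals of $q_u$ over these balls define a continuous odd map into $\R^N$. So every $A\in\cA_\ep$ contains some $u_\ep$ for which all these integrals vanish. We may assume that $E_\ep(u_\ep)\le L+1$. By the Poincar\'e inequality on each ball,
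\begin{equation}\label{qsmall}
\|q_{u_\ep}\|_{L^1(\Sigma)}\le C\ep^{\alpha'-\beta}\lep\to0 .
\end{equation}
We use only \eqref{qsmall} and the condition $u_\ep\in\cU$. By approximation we may therefore take $u_\ep$ smooth.

Pass to a subsequence with $\mu_\ep(u_\ep)\rightharpoonup\mu$ and $\bJ u_\ep\to T'$. Flat convergence passes to almost every slice along a subsequence \cite[4.3.1]{Fe}. So we may assume that, for almost every $z$, we have $q_{u_\ep}(z)\to0$ and $Ju_\ep(\cdot,z)/\pi\to\nu_z$, where $\nu_z$ is the slice of $T'$.

\emph{Step 2: most fibres have degree $d$.}
Let $\Omega=\{t_0<|y|<2t_0\}$ and $f_t(z)=\nu_z(D_t)$. The integer-valued function $f_t$ represents the current $\mathrm p_\#(T'\rest\{|y|<t\})$. For currents of top dimension in $\Sigma$, the flat norm is the $L^1$ norm. The slicing inequalities thus give
\[
\int_{t_0}^{2t_0}\|f_t-d\|_{L^1}\,dt\le C\rho,\qquad
\int_{t_0}^{2t_0}|Df_t|(\Sigma)\,dt\le C\|T'\|(\Omega)\le C\mu(\Omega).
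\]
Choose $t$ at which both integrands are at most three times their means, and let $G=\{f_t=d\}$. The set $\Sigma\setminus G$ has measure at most $C\rho$ and perimeter at most $C\mu(\Omega)$. For small $\rho$, the isoperimetric inequality on $\Sigma$ gives
\begin{equation}\label{iso}
\cH^k(\Sigma\setminus G)\le C\rho^{1/k}\mu(\Omega).
\end{equation}
The constant depends on $t_0$, but not on $\beta$.

\emph{Step 3: integration over the fibres.}
In the tube,
\[
e_\ep(u_\ep)\,\mathrm{vol}_g\ge(1-C_0|y|)\,e_\ep(u_\ep(\cdot,z))\,dy\,d\cH^k(z).
\]
Before choosing $\rho$, fix $t_0$ and $c_0>0$ so small that the weight
\[
\varpi(y)=1-C_0|y|-c_0\mathbf 1_{\{t_0<|y|<2t_0\}}
\]
satisfies $\inf_{D_{3t_0}}\varpi>\theta/(d+1)$. We claim that, for almost every $z\in G$,
\[
\liminf\frac1{\pi\lep}\int\varpi\,e_\ep(u_\ep(\cdot,z))\,dy\ge\theta_\beta .
\]
If not, the hypotheses of Lemma \ref{lem:disc} hold along a subsequence on which these quantities have a limit below $\theta_\beta$. Since $\varpi(y)\to1$ as $y\to0$, the lemma with small $t'$ gives a contradiction.

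By Fatou's lemma and \eqref{iso},
\[
\mu(M)\ge\theta_\beta\cH^k(G)+c_0\mu(\Omega)\ge\theta_\beta\cH^k(\Sigma)+(c_0-C\rho^{1/k})\mu(\Omega).
\]
For small $\rho$, independently of $\beta$, the last term is nonnegative. Letting $\beta\uparrow\alpha$ proves (3).
\end{proof}

\section{Proof of the main results}\label{sec:proof}

\begin{theorem}\label{thm:main}
In either setting, for all small $\ep$ there is a solution $u_\ep\in X$ of \eqref{GL}, with $\mu_\ep(u_\ep)\rightharpoonup\mu_*$ and $\bJ u_\ep\to T$ as $\ep\to0$.
\end{theorem}

\begin{proof}
\emph{Step 1: choice of constants.}
Only finitely many integral cycles of mass at most $L+1$ are supported in $S$. Choose $\rho$ so that none of them other than $T$ is within flat distance $\rho$ of $T$. Choose it also so small that Proposition \ref{prop:class} holds, together with Proposition \ref{prop:rigidN} in setting (N).

We claim that there is $r\in(0,1)$ such that, for small $\ep$,
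\begin{equation}\label{interior}
u\in\cU,\quad E_\ep(u)\le L+1,\quad \mathcal D_\ep(u)\le10r\qquad\Longrightarrow\qquad\bF(\bJ u-T)\le\rho/2 .
\end{equation}
Otherwise, Theorem \ref{thm:gamma} would give an integral cycle supported in $S$, of mass at most $L+1$, at distance between $\rho/2$ and $\rho$ from $T$. In setting (A), decrease $r$ so that Proposition \ref{prop:rigidA} holds as well. Let $\cA_\ep$ and $\mathcal B_\ep$ be given by Proposition \ref{prop:class}.

\emph{Step 2: the penalized functional.}
Let $W(u)=\frac14(1-|u|^2)^2$ for $|u|\le1$, and $W(u)=(|u|-1)^2$ for $|u|\ge1$. This is a $C^2$ function with bounded second derivatives. For $s\in[0,1]$, let $g_s=(1+s\psi)^{2/n}g$. The corresponding energy is
\[
E^s(u)=\frac1{\pi\lep}\int_M(1+s\psi)^{1-2/n}\frac{|du|^2}2+(1+s\psi)\frac{W(u)}{\ep^2}\ \mathrm{vol}_g .
\]
It is concave in $s$, and for $|u|\le1$ it satisfies
\[
\tfrac15\mathcal D_\ep(u)\le\partial_sE^s(u)\le\mathcal D_\ep(u).
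\]
For $0\le\sigma\le r/4$, define on $X$
\[
F_\sigma(u)=\max_{0\le s\le\sigma}\big(E^s(u)-rs-s^2\big).
\]
By uniform concavity, the maximum is attained at a unique $s(u)$, which is Lipschitz on bounded sets. Therefore $F_\sigma$ is $C^1$, and its gradient $\nabla F_\sigma(u)=\nabla E^{s(u)}(u)$ is Lipschitz on bounded sets. The functional $F_\sigma$ is $\iota$-invariant, and $F_\sigma(\Pi u)\le F_\sigma(u)$.

For $|u|\le1$ we have $F_\sigma(u)\ge E_\ep(u)$, and
\begin{align}
\mathcal D_\ep(u)\le r&\ \Longrightarrow\ s(u)=0\text{ and }F_\sigma(u)=E_\ep(u),\label{off}\\
\mathcal D_\ep(u)\ge10r&\ \Longrightarrow\ F_{\sigma'}(u)-F_\sigma(u)\ge\tfrac r2(\sigma'-\sigma)\quad\text{for }\sigma\le\sigma'\le r/4.\label{on}
\end{align}

Let $c(\sigma)=\inf_{A\in\cA_\ep}\max_AF_\sigma$. This is nondecreasing in $\sigma$. By \eqref{off} and properties (2) and (3), $c(\sigma)\to L$ as $\ep\to0$, uniformly in $\sigma$. Hence we can choose $\sigma=\sigma_\ep\to0$ such that $c$ is differentiable at $\sigma$ and $c'(\sigma)<r/8$.

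\emph{Step 3: a critical point of $F_\sigma$.}
Fix a small $\ep$, and let $\tau_i\downarrow0$. For large $i$ there is $A_i\in\cA_\ep$ with
\[
\max_{A_i}F_{\sigma+\tau_i}\le c(\sigma)+r\tau_i/4 .
\]
Let $H_i=\{u\in A_i:F_\sigma(u)\ge c(\sigma)-r\tau_i/8\}$. On $H_i$ we have $F_{\sigma+\tau_i}-F_\sigma\le3r\tau_i/8$. By \eqref{on} and \eqref{interior},
\begin{equation}\label{high}
\mathcal D_\ep(u)<10r\quad\text{and}\quad\bF(\bJ u-T)\le\rho/2\qquad\text{for all }u\in H_i .
\end{equation}
The sets $H_i$ are uniformly bounded in $H^1$, and they are disjoint from $\mathcal B_\ep$.

We claim that $\inf_{H_i}\|\nabla F_\sigma\|\to0$. Suppose instead that $\|\nabla F_\sigma\|\ge\kappa>0$ on $H_i$ along a subsequence. Let $\vartheta_i:A_i\to[0,1]$ be a continuous function of $F_\sigma$ that vanishes off $H_i$ and equals $1$ where $F_\sigma\ge c(\sigma)-r\tau_i/16$. Define
\[
\Phi_i(u)=\Pi\Big(u-\frac{r\tau_i}\kappa\,\vartheta_i(u)\frac{\nabla F_\sigma(u)}{\|\nabla F_\sigma(u)\|}\Big).
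\]
For large $i$, this map takes values in $\cU$, by \eqref{high} and \eqref{Jcont}. It commutes with $\iota$ and is the identity on $A_i\cap\mathcal B_\ep$. So $\Phi_i(A_i)\in\cA_\ep$. On the other hand, for large $i$,
\[
F_\sigma(\Phi_i(u))\le F_\sigma(u)-\tfrac12r\tau_i\vartheta_i(u).
\]
Hence $\max_{\Phi_i(A_i)}F_\sigma<c(\sigma)$, a contradiction. This proves the claim.

We thus have a bounded sequence $u_i\in H_i$ with $\nabla E^{s(u_i)}(u_i)\to0$, and we may assume that $s(u_i)\to s_\ep$. The gradient of $E^s$ is an invertible linear operator plus a compact map. So a subsequence converges strongly in $H^1$, to some $u_\ep$ with $s(u_\ep)=s_\ep$.

The map $u_\ep$ is critical for $E^{s_\ep}$ in $X$, and hence in $H^1$ by averaging over the group generated by $R^2$. As $|u_\ep|\le1$, it is a smooth solution of \eqref{GL} for the metric $g_{s_\ep}$. Moreover,
\[
0\le s_\ep\le\sigma_\ep\to0,\qquad E_\ep(u_\ep)\to L,\qquad
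\mathcal D_\ep(u_\ep)\le10r,\qquad\bF(\bJ u_\ep-T)\le\rho/2 .
\]

\emph{Step 4: the penalization is inactive.}
Every subsequential limit $(\mu,T')$ of the $u_\ep$ is a limit pair to which Proposition \ref{prop:rigidN} or \ref{prop:rigidA} applies. Hence $\mu=\mu_*$. Then $T'$ is supported in $S$, and so $T'=T$ by the choice of $\rho$.

In particular, $\mathcal D_\ep(u_\ep)\to\int\psi\,d\mu_*=0$. By \eqref{off}, $s_\ep=0$ for all small $\ep$. So $u_\ep$ solves \eqref{GL} for the metric $g$ itself.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:net}]
Theorem \ref{thm:main} gives (b)$\Rightarrow$(a), together with the last assertion.

Assume (a). By Theorem \ref{thm:PS}(iii), a subsequential limit $T$ of $\bJ u_\ep$ is a cycle with multiplicity $\pm1$ on each edge. For small $\ep$, the map $u_\ep/|u_\ep|$ is defined outside a thin regular neighbourhood of $\Gamma$. Its winding number about each edge is the multiplicity of $T$. A regular level set of this map is an oriented surface whose boundary is homologous to $T$ within the closed neighbourhood. Hence $T$ vanishes in $H_1(M;\mathbb Z)$.
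\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:axis}]
For $d<\theta<d+1$ this is Theorem \ref{thm:main}. The endpoints follow by a diagonal argument.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Necessity is Theorem \ref{thm:PS}(ii). For $\theta\ge2$, apply Theorem \ref{thm:axis} with $d=\lfloor\theta\rfloor$ and $R=R_{\pi/d}$.

For $\theta=1$, minimize $E_\ep$ among maps with $u\circ R_\varphi=e^{i\varphi}u$. The competitor $\Pi(w/\ep)$ has energy $\cH^k(\Sigma)+o(1)$. The minimizers are smooth solutions that vanish on $\Sigma$. By Theorem \ref{thm:PS}, any limiting varifold contains $\Sigma$ in its support, with density at least one. The energy bound then forces $\mu=\cH^k\rest\Sigma$.
\end{proof}

\appendix
\section{Appendix}

\subsection{Proof of Lemma \ref{lem:dataN}}\label{app:net}

\emph{Construction.}
Fix an integral $2$-current with boundary $T$, and add to it the surfaces swept out by the displacement of the edges. This gives integral currents with boundary $T_p$, of bounded mass and weakly continuous in $p$. Regard them as $1$-forms $\varsigma_p$ with measure coefficients, with signs chosen so that $d\varsigma_p$ represents $T_p$.

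Let $\mathcal G$ be the Green operator of the Hodge Laplacian. The Hodge decomposition is
\[
\varsigma_p=d\varphi_p+\beta_p,\qquad\varphi_p=\mathcal Gd^*\varsigma_p,\qquad\beta_p=d^*\mathcal Gd\varsigma_p+h_p,
\]
where the forms $h_p$ are harmonic and uniformly bounded. The function $\varphi_p$ depends continuously on $p$ in $L^1$.

On a ball disjoint from $\spt T_p$, the form $\varsigma_p$ is the differential of an integer-valued function. Hence $w_p=e^{-2\pi i\varphi_p}$ is smooth off $\spt T_p$, with phase gradient $2\pi\beta_p$. It depends continuously on $p$, locally in $C^1$ away from $\spt T_p$. With $\varrho_p=\dist(\cdot,\spt T_p)$, set
\[
u_{\ep,p}=\min\{1,(\varrho_p/\ep-1)_+\}\,w_p .
\]
The set $\spt T_p$ varies continuously in the Hausdorff distance, so this is continuous in $H^1$.

\emph{Estimates.}
The form $\beta_p-h_p$ is the integral along $T_p$ of a kernel that equals the Euclidean Biot--Savart kernel up to an error $O(\dist^{-1})$. The displaced edges are uniformly smooth arcs. Therefore $|\beta_p|\le C/\varrho_p$ everywhere.

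Fix $\kappa>0$. Call a point of $\spt T_p$ \emph{exceptional} if it lies on a displaced half-edge, within distance $\kappa$ of another half-edge from the same vertex. No two tangents at a vertex are parallel. So, for small $s$, the exceptional points have total length at most $C\kappa$, uniformly in $p$. Near the other points,
\[
|2\pi\beta_p|\le\varrho_p^{-1}+C_\kappa\varrho_p^{-1/2}.
\]
It follows that
\[
\frac12\int_{\{\varrho_p>\ep\}}|2\pi\beta_p|^2\le\pi\big(\bM(T_p)+C\kappa\big)\lep+C_\kappa .
\]
The set $\{\varrho_p<2\ep\}$ has volume $O(\ep^2)$, so the modulus and the potential contribute $O(1)$. Letting $\kappa\to0$ gives the energy bound.

The energy outside any fixed neighbourhood of $\spt T_p$ is $O(1)$ before normalization, which gives the bound on $\mathcal D_\ep$. Finally, $\bJ u_{\ep,p}-T_p$ is represented by $d\big((|u_{\ep,p}|^2-1)\beta_p\big)$. Its flat norm is $O(\ep)$. \qed

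\subsection{Proof of Lemma \ref{lem:dataA}}\label{app:axis}

\emph{Construction.}
Let $\ell_\ep=\ep^\alpha/\lep$ and $a=\ep^\alpha/\lep^3$. Choose $N_1\simeq\ell_\ep^{-k}$ disjoint coordinate cubes in $\Sigma$, of size comparable to $\ell_\ep$, that cover all but $o(1)$ of its measure. Then $N/N_1\to0$. In each cube choose a cutoff $\phi_j$, with $0\le\phi_j\le1$ and $|d\phi_j|\le C\lep/\ell_\ep$, that equals $1$ on all but a fraction $o(1)$ of the cube.

Let $Y$ be the $N$-skeleton of the cube $[-1,1]^{N_1}$. Each $x\in Y$ has at most $N$ coordinates different from $\pm1$. Since $Y$ is $(N-1)$-connected, extension over successive hemispheres gives a continuous odd map $S^N\to Y$. It therefore suffices to define the family on $Y$. Put
\[
h_x=a^d\sum_jx_j\phi_j^d,\qquad
U_\ep(x)=\Pi\Big(\frac{w^d-\chi(y)h_x(z)}{\ep(|w|+\ep)^{d-1}}\Big).
\]
Then $U_\ep(x)\in X$, it is continuous in $x$, and $\iota U_\ep(x)=U_\ep(-x)$. Outside any fixed neighbourhood of $\Sigma$ it has modulus one and bounded gradient.

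\emph{Normal energy.}
Fix $z$. Let $b=|h_x(z)|^{1/d}\le a$, and let $\varrho(y)$ be the distance from $y$ to the roots of $y^d=h_x(z)$. By homogeneity,
\begin{equation}\label{roots}
|y^d-h_x(z)|\ge c\,\varrho(y)\,(|y|+b)^{d-1}.
\end{equation}
Hence the set where $|U_\ep(x)|<1$ lies within $C\ep$ of the roots or of the origin. On this set the $y$-gradient is $O(1/\ep)$, so it carries energy $O(1)$.

In the rest of $D_{2t_0}$, the $y$-gradient has norm $d|y|^{d-1}/|y^d-h_x|$, which is at most $d/\varrho$. So every fibre has energy at most $C\lep$. When $b=a$, the energy of the fibre is
\[
\pi d\log\frac a\ep+\pi d^2\log\frac1a+O(1)=(\theta+o(1))\pi\lep .
\]
For every $x\in Y$, we have $b=a$ outside a subset of $\Sigma$ of measure $o(1)$.

\emph{Tangential energy.}
We have $|dh_x|\le Cb^{d-1}/\lep$. Where $\varrho\le b/2$, we have $|y|\ge b/2$. There, by \eqref{roots}, the $z$-gradient of $U_\ep(x)$ is at most $C/(\lep\max\{\varrho,\ep\})$. Where $\varrho\ge b/2$, it is at most $Cb^{d-1}/(\lep\,(|y|+b)^d)$. The integral of its square over a fibre is therefore $O(1/\lep)$.

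The factor $1+O(|y|)$ in the metric changes the unnormalized energy by $o(\lep)$. We conclude that $E_\ep(U_\ep(x))\le L+o(1)$ and $\mathcal D_\ep(U_\ep(x))\to0$, uniformly in $x$.

Finally, by Theorem \ref{thm:gamma}, any limit of the Jacobians is an integral cycle supported in $\Sigma$. The winding number about $\Sigma$ is $d$, so the limit is $d[\Sigma]$. \qed

\end{document}
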